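\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tK}{\widetilde K}
\newcommand{\tP}{\widetilde\Pi}
\newcommand{\ti}{\widetilde\iota}
\newcommand{\reg}{\zeta^{\mathrm{reg}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
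\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}

\title[Globalization over singular moduli spaces]{Globalization of Perturbative Chern--Simons Theory over Singular Moduli Spaces of Flat Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the perturbative Chern--Simons partition function, to all orders, for every closed oriented 3-manifold, every compact gauge group and every component of the moduli space of flat connections, and we prove that it is a topological invariant. No assumption is made on singularities or stabilizers, and framed links may be included. The invariant is a series in rational powers of $\hbar$ and in $\log\hbar$. Locally it is an oscillatory integral over a Kuranishi chart, with an amplitude given by Feynman graphs. We glue these integrals with a partition of unity made of Wilson loops, using a differential Quantum Master Equation that remains valid at the singular points. For $SU(2)$ on the 3-torus, the smooth stratum gives the leading term $k+2$ and each of the eight singular points adds $-1/8$, in agreement with the exact value $k+1$.
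\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Perturbation theory expands a path integral around a classical solution. When solutions come in families, one obtains a partition function only after integrating these expansions over the moduli space. Cattaneo, Moshayedi and Wernli \cite{CMW}, building on \cite{BCM}, controlled the dependence on the point of expansion for split AKSZ sigma models around constant maps. Their tool is a differential version of the Quantum Master Equation. They singled out Chern--Simons theory around flat connections as a case for further work. There the moduli space $\M$ is often singular, and its points have stabilizers of varying dimension. In this paper we carry out the integration over all of $\M$.

The problem goes back to Witten \cite{Wi}, who computed the one-loop contribution of an acyclic flat connection. Axelrod and Singer \cite{AS1,AS2} defined this contribution to all orders and proved its invariance. The trivial connection on a rational homology sphere was treated in \cite{Ko,BC,KT,Le}, and Wilson loops in \cite{BT,Le}. In the presence of zero modes, the Batalin--Vilkovisky (BV) formalism gives an effective action, which is a formal power series on the cohomology of one flat connection \cite{Co,CM,Ia}. The expected leading term on a smooth component is an integral of torsion \cite{FG,Je,Ro}. Axelrod \cite{Ax} announced an all-order construction for smooth components, with an outline of the proof. The closest result to ours is due to Mnev and Wernli \cite{MW}. They construct a volume form on the smooth irreducible stratum of $\M$ and prove that its cohomology class is independent of the metric. This yields an invariant for each compact component of that stratum.

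At a singular point a different method is needed. The integral over zero modes is then a degenerate oscillatory integral, and it is not determined by a volume form on $\M$. Our construction has three ingredients.

First, at each loop order the Feynman series converges on a fixed ball of residual fields. So it defines an actual oscillatory integral on each Kuranishi chart.

Second, we localize by inserting the observable $1$ in the form $\sum_\alpha\sigma_\alpha(\hol_{L'})$. Here $L'$ is an auxiliary link and the $\sigma_\alpha$ are class functions with small support. Such functions are familiar as holonomy perturbations in Floer theory \cite{Fl,Ta}. Their use here is that the Feynman rules quantize them linearly, so their sum remains exactly $1$ at all loop orders.

Third, we compare the charts at two flat connections by moving the point of expansion along a path in $\M$. We keep the small eigenmodes as residual fields, so that nothing jumps when the path reaches a singular point.

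\subsection{Main results}
Let $M$ be a closed connected oriented 3-manifold, $G$ a compact Lie group with an invariant inner product on its Lie algebra $\g$, and $P\to M$ a principal $G$-bundle. Let $\M$ be the moduli space of flat connections on $P$. For a flat connection $A$ we write $G_A$ for its stabilizer and $h^q_A=\dim H^q(M;\ad A)$.

An \textsf{observable} $O$ consists of a link $L$, a smooth class function $\rho$ of its holonomies, and an open and closed part of the support of $\rho$ in $\M$ (Definition \ref{def:obs}). If $O$ is supported near $[A]$, the Feynman rules at $A$ define an asymptotic series
\[
Z_A(O)=\frac{(2\pi\hbar)^{(h^0_A-h^1_A)/2}}{\vol G_A}\int_{H^1(M;\ad A)}\chi(a)\,\psi(a)\,da ,
\]
where $\psi$ is the perturbative state and $\chi$ is a cutoff. These local integrals glue.

\begin{thm*}[\ref{thm:glue}]
Fix a metric $g$. There is a unique assignment $O\mapsto Z^g(O)$ that is additive under partitions of unity and agrees with $Z_A$ near $[A]$ for every flat connection $A$.
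\end{thm*}

Our main result is that the glued series is a topological invariant.

\begin{thm*}[\ref{thm:main}]
For every component $\cC$ of $\M$, every framed oriented link $L\subset M$, possibly empty, and every smooth class function $\rho$, this construction gives a series
\[
Z(M,L,\rho;\cC)=\sum_{\alpha,j}z_{\alpha,j}\,\hbar^\alpha(\log\hbar)^j
\]
that is independent of the metric and of all other choices, and is invariant under isotopy of $L$. The exponents $\alpha$ are rational with bounded denominator, $\alpha\ge\frac12\min_\cC(h^0_A-h^1_A)$, and $0\le j\le\max_\cC h^1_A$.
\end{thm*}

For the empty link we write $Z(M;\cC)$. At an acyclic connection this is the series of Witten and Axelrod--Singer. On an unobstructed component its leading term is the expected torsion integral (Proposition \ref{prop:smooth}). The next result tests the contribution of the singularities.

\begin{thm*}[\ref{thm:torus}]
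For $G=SU(2)$ and $\langle X,Y\rangle=-\operatorname{tr}XY$, we have $Z(T^3;\M)=2\pi/\hbar-1+o(1)$. The constant term is the sum of eight contributions $-1/8$, one from each singular point of $\M$.
\end{thm*}

With $\hbar=2\pi/(k+2)$ this is $k+1+o(1)$, and $k+1$ is the Witten--Reshetikhin--Turaev invariant of $T^3$. For $G$ simple and simply connected, Witten's prediction is that the quantum invariant of $M$ is asymptotic to $\sum_\cC e^{2\pi ik\,\mathrm{CS}(\cC)}Z(M;\cC)$ at $\hbar=2\pi/(k+h^\vee)$. Our theorem defines this expression for every $M$. We do not prove the prediction itself, and we do not compare our series with that of \cite{MW} beyond the leading order.

\subsection{Summary}
\begin{itemize}
\item Section \ref{sec:BV} introduces residual fields, families of gauge fixings and observables.
\item Section \ref{sec:quant} defines the state, proves its convergence and defines the local integrals.
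\item Section \ref{sec:dQME} proves the differential Quantum Master Equation.
\item Section \ref{sec:choices} treats changes of the flat connection and of the metric.
\item Section \ref{sec:glob} proves the main theorems, and Section \ref{sec:ex} contains examples.
\end{itemize}
Appendix \ref{app:prop} contains the analysis of the propagator. Appendix \ref{app:flat} proves the facts we need about flat connections.

\section{The BV formalism for Chern--Simons theory}\label{sec:BV}

\subsection{Fields}
Let $E=\Omega^\bullet(M;\ad P)$, with the pairing $(\alpha,\alpha')=\int_M\langle\alpha\wedge\alpha'\rangle$. We allow coefficients in an auxiliary graded commutative algebra, written on the right, and use the Koszul sign rule. This algebra contains a constant $\eps$ of degree $-1$, which serves to make odd derivations even. A \textsf{superfield} is an element of total degree $1$. The action at a flat connection $A$, with $d=d_A$, is
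\[
S_A(\phi)=\tfrac12(\phi,d\phi)+S^{\rm int}(\phi),\qquad S^{\rm int}(\phi)=\tfrac16(\phi,[\phi,\phi]).
\]
We write $\partial_u$ for the derivative of a functional in the direction of a superfield $u$.

An operator $T$ of degree $-1$ is \textsf{symmetric} if $(\alpha,T\alpha')=(\alpha',T\alpha)$ for all $\alpha,\alpha'$ of total degree $2$. Its kernel is the form on $M\times M$ that represents this bilinear form. Contraction with the kernel is a second order operator $\partial_T$, normalized by
\begin{equation}\label{eq:contraction}
\partial_T\,e^{(\alpha,\phi)}=\tfrac12(\alpha,T\alpha)\,e^{(\alpha,\phi)} .
\end{equation}

\subsection{Residual fields}
\begin{defn}[Datum]
A \textsf{datum} consists of a flat connection $A$, a metric $g$, and a number $\lambda>0$ that is not an eigenvalue of $\square=dd^*+d^*d$. The space $V$ of \textsf{residual fields} is spanned by the eigenforms with eigenvalue less than $\lambda$. The datum is \textsf{minimal} if $V$ is the space $\cH_A$ of harmonic forms.
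\end{defn}

Let $\iota\colon V\to E$ be the inclusion and $p\colon E\to V$ the orthogonal projection. Put $\Pi=\iota p$, $d_V=pd\iota$ and $K=d^*\square^{-1}(1-\Pi)$. Then $K$ is symmetric and
\begin{equation}\label{eq:hodge}
dK+Kd=1-\Pi,\qquad K^2=0,\qquad K\Pi=\Pi K=0 .
\end{equation}
We write a residual superfield as $v=c+a+a^++c^+$, with components in $V^0,\dots,V^3$. Their coordinates have degrees $1,0,-1,-2$. The BV Laplacian $\Delta$ on $V[1]$ is normalized by $\eps\Delta=-\partial_{\eps\cdot1}$.

The following is the Kuranishi description of $\M$; see Appendix \ref{app:flat}.

\begin{lem}\label{lem:kur}
For $a$ in a small ball $U\subset V^1$, the equation $b=a-\frac12K[b,b]$ has a unique small solution $b(a)\in E^1$, analytic in $a$. Put $f(a)=S_A(b(a))$.
\begin{enumerate}
\item The point $a$ is critical for $f$ if and only if $A+b(a)$ is flat. Every flat connection $A+b$ with $b$ small and $Kb=0$ arises in this way.
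\item There are linear maps $X(a)\colon V^0\to V^1$, analytic in $a$, with $df_a\circ X(a)=0$ and $X(0)=d_V$. If $B=A+b(a)$ is flat, then $\ker X(a)=p(\operatorname{Lie}G_B)$ and $\im X(a)=p(\ker K\cap d_BE^0)$.
\item For a minimal datum, $X(a)c=[a,c]$. The map $\Crit f/G_A\to\M$ preserves stabilizers and is a homeomorphism onto an open set $\M_A$.
\end{enumerate}
\end{lem}

We say that a critical point $a$ \textsf{lies over} $[A+b(a)]\in\M$. For a minimal datum we take $U$ so small that the analytic function $f$ vanishes on its critical set.

\subsection{Families}
Let $L\subset M$ be a link and $I=[0,1]$.

\begin{defn}[Family]
A \textsf{family} is a smooth path of data $(A_t,g_t,\lambda)$, $t\in I$, of one of two kinds.
\begin{itemize}
\item In a \textsf{connection family}, $g_t$ is constant.
\item In a \textsf{metric family}, $A_t$ is constant, the data are minimal, and $g_t$ is constant near $L$.
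\end{itemize}
A single datum is regarded as a constant family.
\end{defn}

In a connection family the cohomology may jump, but $\Pi$ and $K$ are smooth in $t$. We identify all spaces of residual fields with $V=V_{t=0}$ by solving $\dot\iota=\dot\Pi\iota$. Then $p\dot\iota=0$, so the identification preserves the pairing. In a connection family it also preserves the $L^2$ product. In a metric family it preserves cohomology classes.

Put $\delta=dt\,\partial_t$, and write $Y'=[\delta,Y]$ for an operator $Y$. Let
\[
D=\delta+d,\qquad R=\delta A,\qquad F=D^2=\ad_R .
\]
Flatness gives $dR=0$. The field $R$ plays the role of the $R$-vertex of \cite{CMW}. We define
\begin{gather*}
\tK=K-KK',\qquad \ti=\iota-K\iota',\qquad \tP=\Pi-K\Pi'+\Pi'K,\\
\phi_v=\ti v-KR,\qquad s(v)=\tfrac12(v,d_Vv)+(pR,v).
\end{gather*}
Extended propagators of this type appear in \cite{AS2,MW}.

\begin{lem}\label{lem:alg}
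The operator $\tK$ is symmetric, $\tK^2=0$ and $\tK\phi_v=0$. The operator $\tP$ is the composite of $\ti$ with its adjoint. Moreover $d_V'=pF\iota$, and
\begin{align}
[D,\tK]&=1-\tP+KFK,\label{eq:DK}\\
D\phi_v&=\ti(d_Vv+pR)-R+KF\phi_v .\label{eq:Dphi}
\end{align}
\end{lem}

\begin{proof}
Differentiating \eqref{eq:hodge} and $d\iota=\iota d_V$ gives
\begin{gather*}
K'K=KK',\qquad K'\iota=K\iota',\qquad \Pi K'=-\Pi'K,\\
[d,K']=\Pi'+FK-KF,\qquad F\iota-d\iota'=\iota'd_V+\iota d_V' .
\end{gather*}
The first two relations give the assertions on $\tK$. We have $\ti=(1-K\Pi')\iota$, whose adjoint is $p(1+\Pi'K)$, and the composite of these is $\tP$. Applying $p$ to the last relation gives $d_V'=pF\iota$. Since $dt^2=0$,
\[
[D,\tK]=K'+1-\Pi-(1-\Pi)K'+K[d,K']=1-\Pi+\Pi K'+K\Pi'+KFK,
\]
which is \eqref{eq:DK}. Finally,
\[
D\phi_v=\iota'v+\iota d_Vv-(1-\Pi)(\iota'v+R)+Kd\iota'v .
\]
Substituting $\Pi\iota'=0$ and $Kd\iota'=KF\iota-K\iota'd_V$ gives \eqref{eq:Dphi}.
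\end{proof}

\subsection{Observables}
Let $L$ be an oriented link with $m\ge0$ components. A \textsf{class function} is a smooth function $\rho$ on $G^m$ that is invariant under conjugation in each variable. It defines the Wilson functional $W_\rho(A)=\rho(\hol_LA)$. On a superfield, $W_\rho$ sees only the 1-form component. Let $\Sigma(L,\rho)\subset\M$ be the compact set of classes whose holonomy lies in the support of $\rho$.

\begin{defn}[Observable]\label{def:obs}
An \textsf{observable} is a triple $O=(L,\rho,C)$, where $C$ is an open and closed subset of $\Sigma(L,\rho)$. We call $C$ the \textsf{support} of $O$. For disjoint links we put $OO'=(L\sqcup L',\rho\otimes\rho',C\cap C')$.
\end{defn}

\begin{defn}[Partition of unity]
A \textsf{partition of unity} is a finite collection of observables $(L',\sigma_\alpha,C_{\alpha j})$ such that $\sigma_\alpha\ge0$, $\sum_\alpha\sigma_\alpha=1$ and $\Sigma(L',\sigma_\alpha)=\bigsqcup_jC_{\alpha j}$.
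\end{defn}

The sets $C_{\alpha j}$ are needed because Wilson loops do not separate the points of $\M$ for every $G$. They do separate them up to a finite ambiguity, which gives the following lemma (Appendix \ref{app:flat}).

\begin{lem}\label{lem:pou}
There is a link $L'$ such that every open cover of $\M$ has a subordinate partition of unity on $L'$. Any link whose components are freely homotopic to those of $L'$ has the same property. In particular, $L'$ can be chosen to avoid a given link and a given ball.
\end{lem}

\section{Perturbative quantization}\label{sec:quant}

\subsection{The propagator}
Let $C_2(M)$ be the real oriented blow-up of the diagonal in $M\times M$. Its boundary is the sphere bundle $SM$. Over $M\times I$ we give $TM$ the metric connection $\nabla$ that is Levi-Civita along $M$ and equals $\partial_t+\frac12g^{-1}\dot g$ along $I$. Let $\omega\in\Omega^2(SM\times I)$ be its global angular form, that is, the Chern--Weil image of the normalized equivariant volume form of $S^2$. It is closed, and odd under the antipodal map. Let $\mathrm{Cas}\in\g\otimes\g$ be the inverse of the inner product.

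\begin{prop}\label{prop:prop}
For every family the following hold.
\begin{enumerate}
\item The kernel $\zeta$ of $\tK$ is a smooth form on $C_2(M)\times I$. For the appropriate orientation of the spheres, its boundary value is $\omega\otimes\mathrm{Cas}+\reg$, where $\reg$ is pulled back from $M\times I$.
\item Let $u$ be a smooth superfield. Suppose that the kernel $\int_y\zeta(x,y)\ad_{u(y)}\zeta(y,x')$ of $\tK\ad_u\tK$ is smooth on $C_2(M)\times I$, with boundary value pulled back from $M\times I$. Then that value is $\int_y\zeta(x,y)\ad_{u(y)}\zeta(y,x)$.
\end{enumerate}
\end{prop}

For acyclic metric families, part (1) is due to Axelrod and Singer \cite{AS2}. We prove the proposition in Appendix \ref{app:prop}.

\subsection{Feynman graphs and rules}
We define the formal functional
\begin{equation}\label{eq:W}
\W(\phi)=e^{i\hbar\partial_{\tK}}\Big(e^{\frac i\hbar S^{\rm int}(\phi)}\,W_\rho(A+\phi)\Big)
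\end{equation}
by its Wick expansion. This is a sum over graphs, not necessarily connected, with the following rules.
\begin{itemize}
\item Bulk vertices are trivalent, carry $\frac i\hbar S^{\rm int}$, and are integrated over $M$.
\item Link vertices are univalent and are integrated over $L$. They come from the expansion of $W_\rho$ in iterated integrals.
\item Leaves carry $\phi$.
\item An edge between distinct vertices carries $i\hbar\zeta$. A tadpole carries $i\hbar\reg$.
\end{itemize}
The configuration space of a graph $\Gamma$ has a compactification $C_\Gamma$, a manifold with corners on which the edge maps to $C_2(M)$ are smooth \cite{AS2,BT,Le}. So every integral converges by Proposition \ref{prop:prop}.

The functional $\W$ is linear in $\rho$. It is unchanged if we add a link $L'$ and replace $\rho$ by $\rho\otimes1$, since a vertex on $L'$ would differentiate the constant function.

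\subsection{The covariant state}
On the eigenforms with eigenvalue greater than $\lambda$, let
\[
\cT=\det(\square|_{E^0})^{3/4}\det(\square|_{E^1})^{-1/4}
\]
be defined by zeta regularization, and let $\eta_A$ be the eta invariant of $*d$ on the coexact 1-forms among them. Let $\eta_0$ be the eta invariant of $*d$ on all untwisted coexact 1-forms. Let $\nu(t)$ be the $L^2$ density of $V^1$ divided by that of $V^0$, normalized by $\nu(0)=1$. Thus $\nu=1$ except in metric families. We put
\[
\cN=\nu\,\cT\exp\Big(\frac{\pi i}4(\eta_A-\eta_0\dim G)-\beta(\hbar)\eta_0\Big).
\]
Here $\beta(\hbar)\in\hbar\,\mathbb{C}[[\hbar]]$ is the series of Proposition \ref{prop:ward}. It depends only on $\g$ and its inner product. The term $\beta\eta_0$ is the gravitational counterterm of \cite{AS2}, normalized so that no framing of $M$ is needed.

\begin{defn}[Covariant state]
The \textsf{covariant state} of a family is
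\[
\psi(v)=\cN\,e^{\frac i\hbar s(v)}\,\W(\phi_v).
\]
It has total degree zero. It is a formal power series in $v$ whose coefficients are Laurent series in $\hbar$ with values in $\Omega^\bullet(I)$.
\end{defn}

\subsection{Convergence}
Call $\rho$ \textsf{polynomial} if it is a finite linear combination of characters. Such functions are analytic, and they are dense among class functions in the $C^\infty$ topology.

\begin{prop}\label{prop:conv}
There is a ball $U\subset V^1$, independent of $(L,\rho)$ and with radius locally uniform in the datum, such that for polynomial $\rho$
\[
\psi=e^{if(a)/\hbar}\sum_{n\ge-n_0}\hbar^n\psi_n .
\]
Each $\psi_n$ is a polynomial in $c,a^+,c^+,dt$ with coefficients of the form
\begin{equation}\label{eq:local}
(\mathcal D\rho)\big(\hol_L(A+b(a))\big).
\end{equation}
Here $\mathcal D$ is a left-invariant differential operator on $G^m$, independent of $\rho$, analytic in $a\in U$ and smooth in $t$.

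For a single minimal datum,
\begin{equation}\label{eq:amp}
\psi|_{V^1}=\cN e^{if/\hbar}\sum_{n\ge0}(i\hbar)^nu_n,\qquad u_0=w\cdot W_\rho(A+b(a)).
\end{equation}
The function $w$ is positive and independent of $(L,\rho)$, and $w(0)=1$. The $u_n$ are real if $\rho$ is real.
\end{prop}

\begin{proof}
The variables of positive degree, $c$ and $dt$, are odd and finite in number. So only bounded powers of $c^+$ occur in degree zero, and we may treat all variables other than $a$ as nilpotent. They generate a finite-dimensional algebra, which we norm so that its generators are as small as we wish. We let $a$ be complex.

Let $r$ be the distance to the diagonal. By Proposition \ref{prop:prop}, the coefficients of $\zeta$ and of its $t$-derivatives are $O(r^{-2})$. Hence $\tK$ is bounded on continuous forms. The sum over rooted trees is the solution of
\[
\mathbf b=\phi_v-\tfrac12\tK[\mathbf b,\mathbf b],
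\]
so it converges uniformly for $a$ in a ball, and it equals $b(a)$ modulo nilpotents. The trees without link vertices, together with $s$, exponentiate to $\exp\frac i\hbar(f+\text{nilpotent})$. This accounts for the phase and for the finitely many negative powers of $\hbar$.

Every other connected component is obtained by attaching leaves $\mathbf b$ to one of the following.
\begin{enumerate}
\item[(a)] A single link vertex.
\item[(b)] A circle, which gives a wheel of order $\hbar^0$.
\item[(c)] The edges of a leafless graph with $n$ bulk vertices and $l$ link vertices, $n+l>0$. This has order $\hbar^{(n+l)/2}$.
\end{enumerate}
At each order there are finitely many graphs of type (c). An edge with $j$ leaves attached carries the kernel of $(-\tK\ad_{\mathbf b})^j\tK$. In dimension three, the convolution of four kernels of size $O(r^{-2})$ converges absolutely and is continuous, also on the diagonal. So for $j\ge3$ this kernel is a continuous form on $M\times M$, of norm at most $C'(C\|\mathbf b\|_\infty)^j$. The constant $C$ depends only on the bound for $\zeta$. On a ball where $C\|\mathbf b\|_\infty<1$, the sum over $j\ge3$ therefore converges to a continuous kernel, analytic in $a$. The same estimate sums the wheels of length at least four. What remains at each order is a finite sum of integrals, over compact spaces $C_\Gamma$, of continuous forms that are analytic in $a$. The $t$-derivatives are estimated in the same way.

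The components of type (a) replace the parallel transport of $A$ along $L$ by that of $A+\mathbf b$. Each remaining link vertex inserts an element of $\g$ into a holonomy. After transport to a base point, this is a left-invariant derivative of $\rho$. A finite Taylor expansion in the nilpotent part of $\mathbf b$ now gives \eqref{eq:local}.

In \eqref{eq:amp}, $w$ is the exponential of the sum of wheels. Each graph is a real integral times a power of $i\hbar$, which gives the last assertion.
\end{proof}

We use \eqref{eq:local} to define $\psi$ on $U$ for every smooth class function $\rho$. Two consequences will be used repeatedly.
\begin{enumerate}
\item[(C1)] A linear differential identity between states that holds for formal series in $v$ holds on the ball, order by order in $\hbar$. This follows from analyticity for polynomial $\rho$, and then from continuity for all $\rho$.
\item[(C2)] The state vanishes identically near any critical point that does not lie over $\Sigma(L,\rho)$.
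\end{enumerate}

\subsection{Local integrals}
We recall a classical theorem \cite{Ma}, \cite[Chapters 6--7]{AGV}. Let $f$ be real analytic on a ball in $\R^n$ and zero on its critical set. For smooth $u$ supported in a fixed compact set, $\int ue^{if/\hbar}$ has an asymptotic expansion as $\hbar\to0^+$ in the terms $\hbar^\alpha(\log\hbar)^j$. Here $0\le j\le n$ and $\alpha\in\frac1N\mathbb Z_{\ge0}$, with $N$ independent of $u$. The expansion is zero if $u$ vanishes near the critical set.

A \textsf{cutoff} for $O=(L,\rho,C)$ is a compactly supported smooth function $\chi$ that equals $1$ near the critical points over $C$ and $0$ near the critical points over $\Sigma(L,\rho)\setminus C$.

\begin{defn}[Local integral]
Let $O$ be supported in $\M_A$. Using the minimal datum at $A$, we define
\begin{equation}\label{eq:ZA}
Z_A(O)=\frac{(2\pi\hbar)^{(h^0_A-h^1_A)/2}}{\vol G_A}\int_U\chi\,\psi|_{V^1}\,da
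\end{equation}
by expanding each term of \eqref{eq:amp} asymptotically. The measure $da$ and the volume of $G_A$ are those of the $L^2$ products on $\cH^1_A$ and $\cH^0_A$.
\end{defn}

A cutoff exists by Lemma \ref{lem:kur}(3). By (C2), the series does not depend on the cutoff. It depends on $A$ only through its gauge equivalence class.

\begin{lem}\label{lem:sum}
For a partition of unity $(O_{\alpha j})$ on a link disjoint from $L$, we have $Z_A(O)=\sum_{\alpha,j}Z_A(OO_{\alpha j})$.
\end{lem}

\begin{proof}
Let $\chi$ and $\chi_{\alpha j}$ be cutoffs for $O$ and $OO_{\alpha j}$. Both $\chi$ and $\sum_j\chi_{\alpha j}$ are cutoffs for the observable $(L\sqcup L',\rho\otimes\sigma_\alpha,C\cap\Sigma(L',\sigma_\alpha))$. So after summing over $j$ we may use $\chi$ for every $\alpha$. By linearity, the sum over $\alpha$ is the integral of the state of $\rho\otimes1$, which is the state of $\rho$.
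\end{proof}

\section{The differential Quantum Master Equation}\label{sec:dQME}

For a superfield $u$ we write $q_u(\phi)=\frac12(\phi,[u,\phi])=\partial_uS^{\rm int}$. A \textsf{constant ghost} is a superfield of form degree zero that is independent of $t$ and parallel for every $A_t$.

\begin{thm}[dQME]\label{thm:dQME}
For every family, the covariant state satisfies
\begin{equation}\label{eq:dQME}
(\delta-i\hbar\Delta)\psi=0 .
\end{equation}
For every constant ghost $u$ it satisfies
\begin{equation}\label{eq:ghost}
\partial_u\psi=\tfrac i\hbar\,q_u(\iota v)\,\psi .
\end{equation}
\end{thm}

As in \cite{CMW}, we reduce the theorem to identities between sums of graphs. Let $\partial^L_u\W$ be the part of $\partial_u\W$ in which the leaf $u$ is attached to a link vertex. Let $\tau_u=\partial_{\tK}q_u$ be the tadpole with one leaf $u$. Suppose that the kernel of $T$ is smooth on $C_2(M)\times I$, with boundary value pulled back from $M\times I$. Then $i\hbar\,\partial_T\W$ denotes the sum over graphs in which one marked edge carries this kernel in place of $\zeta$. A marked tadpole carries the boundary value.

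\begin{prop}\label{prop:ward}
The following hold.
\begin{enumerate}
\item There is a series $\beta\in\hbar\,\mathbb C[[\hbar]]$, depending only on $\g$ and its inner product, such that
\begin{equation}\label{eq:ward}
\eps\delta\big(\W(\phi)\big)=\big(\partial_{\eps D\phi}+i\hbar\,\partial_{\eps(KFK-\tP)}+\partial^L_{\eps R}+\beta\,\eps\delta\eta_0\big)\W(\phi).
\end{equation}
\item If $u=\eps R$, or if $u$ is a constant ghost, then
\begin{equation}\label{eq:leaf}
(\partial_u-\partial_u^L)\W(\phi)=\big(\tfrac i\hbar q_u(\phi)-\tau_u-\partial_{\tK[u,\phi]}-i\hbar\,\partial_{\tK\ad_u\tK}\big)\W(\phi).
\end{equation}
\item The normalization satisfies
\begin{equation}\label{eq:norm}
\eps\delta\log\cN=-\tau_{\eps R}-\beta\,\eps\delta\eta_0 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:dQME}]
Put $\Psi(v)=\W(\phi_v)$ and $u=\eps R$, and let $\nabla s=d_Vv+pR$ be the gradient of $s$. We have $\tK\ad_u=-\eps KF$. Insert \eqref{eq:Dphi} into \eqref{eq:ward}, and use \eqref{eq:leaf} to eliminate $\partial_u-\partial^L_u$. The terms containing $KF\phi_v$ cancel, and so do those containing $KFK$. By Lemma \ref{lem:alg}, we have $\partial_{\eps\tP}\W(\phi_v)=-\eps\Delta\Psi$ and $q_u(\phi_v)=\eps\delta s$. We are left with
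\[
\eps\delta\Psi=\big(\partial_{\eps\nabla s}+i\hbar\,\eps\Delta-\tfrac i\hbar\eps\delta s+\tau_u+\beta\,\eps\delta\eta_0\big)\Psi .
\]
Now $\Delta s=0$ for degree reasons, and $(\nabla s,\nabla s)=0$ because $d_V^2=0$ and $dR=0$. Hence
\[
i\hbar\,\eps\Delta(e^{is/\hbar}\Psi)=e^{is/\hbar}(\partial_{\eps\nabla s}+i\hbar\,\eps\Delta)\Psi .
\]
Together with \eqref{eq:norm}, these two equations give \eqref{eq:dQME}.

Now let $u$ be a constant ghost. Then $\ad_u$ anticommutes with $\tK$. By Lemma \ref{lem:alg}, both $\tK\ad_u\tK$ and $\tK[u,\phi_v]$ vanish. For reasons of form degree, $\tau_u=0$ and $\partial_u^L\W=0$. We also have $\ti u=u$ and $\partial_us=0$. Finally $q_u(\phi_v)=q_u(\iota v)$, because $\im K$ is preserved by $\ad_u$ and pairs trivially with $\im K+\im\iota$. So \eqref{eq:leaf} reduces to \eqref{eq:ghost}. For a single datum this decoupling of constant ghosts was observed in \cite{CM}.
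\end{proof}

\subsection{Proof of Equation \eqref{eq:ward}}
We apply Stokes' theorem to $C_\Gamma\times I\to I$ and sum over graphs. The vertex tensors are parallel, so the differential acts in three places.
\begin{itemize}
\item On the leaves it gives $\partial_{\eps D\phi}$.
\item On the parallel transports along $L$ it gives $\partial^L_{\eps R}$.
\item On an edge it gives $\eps D\zeta$. By \eqref{eq:DK}, this is the kernel of $\eps(KFK-\tP)$ away from the diagonal. Since $\omega$ is closed, its boundary value is $\eps D\reg$, which is the derivative of a tadpole.
\end{itemize}
In particular, the kernel of $\eps KFK$ satisfies the hypothesis of Proposition \ref{prop:prop}(2). It remains to evaluate the faces of $C_\Gamma$.

On a face, a set $S$ of at least two vertices collapses, either in the bulk or at a point of $L$. In the second case $S$ contains a link vertex. We expand each edge between distinct vertices of $S$ as $\omega\otimes\mathrm{Cas}+\reg$. In a given term, let $\Gamma_S$ be the graph on $S$ formed by the edges that carry $\omega$. All other factors are constant along the fiber of relative positions. So we must integrate a product of scalar forms $\omega$ over this fiber. The following arguments from \cite{Ko,BT} show that the integral vanishes in three cases.
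\begin{itemize}
\item Suppose that $\Gamma_S$ is disconnected and $S$ is not a pair of link vertices. Translate one component, along the tangent to $L$ if the collapse is on $L$. This is a generically nonzero vertical vector field that fixes all edge directions.
\item Suppose that $|S|\ge3$ and a bulk vertex is univalent in $\Gamma_S$. Sliding it along its edge gives such a vector field.
\item Suppose that a bulk vertex $x$ is bivalent in $\Gamma_S$, with neighbors $y$ and $y'$, possibly equal. The involution $x\mapsto y+y'-x$ preserves the integrand and reverses the orientation of the fiber.
\end{itemize}
Three kinds of terms survive.

\emph{Principal faces.} Here $S$ is a pair of vertices joined by one $\omega$-edge, at least one of them in the bulk, or a pair of link vertices with no $\omega$-edge. Integrating $\omega$ merges the two vertices by contraction with $\mathrm{Cas}$; this is the contribution of the identity operator in \eqref{eq:DK}. Two bulk vertices merge to $([\phi,\phi],[\phi,\phi])$, which is zero by the Jacobi identity. A bulk vertex and a link vertex merge to an insertion of $\frac12[\phi,\phi]$ in the holonomy. The collisions of two link vertices are the boundary terms produced by an insertion of $d\phi$. These last two contributions cancel by gauge invariance,
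\[
\partial_{\eps(d\phi+\frac12[\phi,\phi])}W_\rho(A+\phi)=0,
\]
which is the STU relation. The factors $\reg$ inside $S$, on edges and on tadpoles, are exactly the self-contractions of the merged vertex. So the sum of the principal faces is the Wick contraction of a vertex that is identically zero.

\emph{A leafless component of $\Gamma$ collapsing on $L$, with $\omega$ on all edges.} If it has $n$ bulk vertices and $l$ link vertices, the integrand has degree $3n+l$ and the fiber has dimension $3n+l-2$. The fiber integral is a 2-form on $L\times I$. The metric near $L$ does not depend on $t$, so this form is pulled back from $L$ and vanishes.

\emph{A leafless component collapsing in the bulk, with $\omega$ on all edges.} If it has $n$ vertices, the integrand has degree $3n$ and the fiber has dimension $3n-4$. The fiber integral is the Chern--Weil form of an invariant quadratic polynomial on $\mathfrak{so}(3)$. Hence it is a universal multiple of $p_1(\nabla)$. The component has order $\hbar^{n/2}$, and its Lie algebra factor is a number. By \cite{APS}, $\int_Mp_1(\nabla)$ is a universal multiple of $\delta\eta_0$. The other components of $\Gamma$ are unaffected. Summing over the collapsing component defines $\beta$ and gives the last term of \eqref{eq:ward}. \qed

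\subsection{Proof of Equation \eqref{eq:leaf}}
The left side is the sum over graphs with one leaf $u$ at a bulk vertex $y$. We integrate over $y$ first, which is allowed by absolute convergence. There are four possibilities for the other two half-edges at $y$.
\begin{itemize}
\item Both are leaves. This gives the factor $\frac i\hbar q_u(\phi)$.
\item They form a tadpole. This gives the factor $\frac i\hbar\cdot i\hbar\,\tau_u=-\tau_u$.
\item One is a leaf and the other belongs to an edge. This gives a leaf $-\tK[u,\phi]$.
\item They belong to two edges. This gives one edge carrying $-\tK\ad_u\tK$.
\end{itemize}
In the last case the new edge may be a tadpole. It then carries the correct form by Proposition \ref{prop:prop}(2). The hypothesis of that statement was checked above for $u=\eps R$, and for a constant ghost the kernel is zero. \qed

\subsection{Proof of Equation \eqref{eq:norm}}
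In a local flat trivialization, the heat kernel of $\square$ equals the untwisted heat kernel tensored with $1_\g$, up to an error that is $O(\sigma^\infty)$ in $C^\infty$ as the time $\sigma$ tends to $0$.

Let $Q$ be the odd signature operator. The derivative $\dot\eta_A$ is a universal multiple of the constant term of $\sigma^{1/2}\Tr(\dot Qe^{-\sigma Q^2})$ as $\sigma\to0$ \cite{APS}. In a metric family this gives $\dot\eta_A=\dot\eta_0\dim G$. In a connection family it gives $\dot\eta_A=0$, because $\ad_{\dot A}$ is trace-free on $\g$. So $\eta_A-\eta_0\dim G$ is constant in both cases.

In a metric family $R=0$. The product $\nu\cT$ is constant, because the Ray--Singer metric on the determinant of cohomology of an orthogonal flat bundle is independent of $g$ in odd dimensions \cite{RS,BZ}. This proves \eqref{eq:norm} for metric families.

In a connection family, write $\cT=\prod_q\det(d^*d|_{E^q})^{(-1)^q/4}$, where the determinants are taken on the coexact modes above $\lambda$. Differentiating the zeta functions gives
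\[
\partial_t\log\cT=\frac12\sum_q(-1)^q\int_0^\infty\Tr\big(d^*e^{-\sigma\square}(1-\Pi)\ad_{\dot A}\big|_{E^q}\big)\,d\sigma .
\]
No regularization is needed at $\sigma=0$. Indeed, only the part of the kernel that is trace-free on $\g$ contributes, and this part stays bounded. Its integral over $\sigma$ is the trace-free part of the kernel of $K$. In a flat trivialization that part is smooth, and it restricts on the diagonal to the trace-free part of $\reg$. For a smooth kernel, \eqref{eq:contraction} gives
\[
\partial_Tq_u=-\tfrac12\sum_q(-1)^q\Tr(T\ad_u|_{E^q}).
\]
Hence $\eps\delta\log\cT=-\tau_{\eps R}$. \qed

\section{Dependence on choices}\label{sec:choices}

\subsection{Stokes' theorem in the presence of a stabilizer}
Consider a family, and a compact group $H$ of gauge transformations that fixes every $A_t$. Its Lie algebra $\fh$ consists of constant ghosts, and the identification of the residual fields with $V$ is $H$-equivariant. Write $V^0=\fh\oplus\fm$ orthogonally. Let
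\[
\mathbb D_t=\{a_t+y:\ y\in N_t,\ |y|\le r\}\subset U
\]
be a smooth family of discs. We assume that $a_t$ is fixed by $H$, and that $N_t\subset V^1$ is an $H$-invariant subspace of codimension $\dim\fm$. Let $N_t^\circ\subset V^2$ be its annihilator, and put
\[
\cL_t=\{c\in\fm,\quad a\in\mathbb D_t,\quad a^+\in N_t^\circ,\quad c^+=0\}.
\]
This is a Lagrangian in the odd symplectic space obtained from $V[1]$ by dropping $\fh$ and its dual. We give it the Euclidean measure in $a$. The Berezin measure in $c,a^+$ is normalized by
\[
\int e^{\frac i\hbar(a^+,Yc)}=\det Y\qquad\text{for linear maps }Y\colon\fm\to V^1/N_t .
\]
The determinant uses the Euclidean volumes, with orientations chosen continuously in $t$. Write $\psi=\psi^{(0)}+dt\,\psi^{(1)}$.

\begin{lem}\label{lem:stokes}
Suppose that every critical point of $f_t|_{\mathbb D_t}$ is critical for $f_t$, and that no critical point on $\partial\mathbb D_t$ lies over the support of $O$. Then there is a smooth family $\chi_t$ of cutoffs for $O$ on the open discs, and
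\[
J(t)=\int_{\cL_t}\chi_t\,\psi^{(0)}
\]
satisfies $J(0)=J(1)$ to all orders in $\hbar$.
\end{lem}

\begin{proof}
The pairs $(a,t)$ with $a\in\mathbb D_t$ critical and over $C$ form a compact set. It misses the boundaries of the discs, and it misses the corresponding compact set for $\Sigma(L,\rho)\setminus C$. So $\chi$ exists. We extend it to be constant in the directions normal to the discs.

Split $\Delta=\Delta_\fh+\Delta'$, where $\Delta_\fh=\pm\sum_\mu\partial^2/\partial c^+_\mu\partial c^\mu$ for an orthonormal basis $e_\mu$ of $\fh$. By \eqref{eq:ghost},
\[
\partial\psi/\partial c^\mu=\tfrac i\hbar m_\mu\psi,\qquad m_\mu=\pm(a^+,[e_\mu,a])\pm(c^+,[e_\mu,c]).
\]
The function $m_\mu$ vanishes on $\cL_t$, because there $c^+=0$ and $[e_\mu,a]\in N_t$. Also $\partial m_\mu/\partial c_\mu^+=0$, because $[e_\mu,c]$ is orthogonal to $e_\mu$. Hence $\Delta_\fh\psi=0$ on $\cL_t$. By the dQME and (C1), on $\cL_t$ we have
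\[
\Delta'\psi^{(0)}=0,\qquad \partial_t\psi^{(0)}=-i\hbar\Delta'\psi^{(1)} .
\]

For compactly supported $\Phi$, the finite-dimensional BV formalism \cite{Sc} gives
\[
\int_{\cL_t}\Delta'\Phi=0,\qquad \frac d{dt}\int_{\cL_t}\Phi=\int_{\cL_t}\vartheta_t\,\Delta'\Phi .
\]
Here $\pm\vartheta_t$ is the Hamiltonian of the cotangent lift of the Euclidean motion that moves $\mathbb D_t$. Therefore
\[
\dot J=\int_{\cL_t}\Big(\dot\chi\,\psi^{(0)}+i\hbar[\Delta',\chi]\psi^{(1)}+\vartheta_t[\Delta',\chi]\psi^{(0)}\Big).
\]
Every term contains a derivative of $\chi$. Near a critical point $(a,t)$, either $\chi$ is constant or $\psi$ vanishes by (C2). By non-stationary phase, each order of the integrand thus contributes $O(\hbar^\infty)$, uniformly in $t$. If $\psi$ is truncated at order $\hbar^n$, the computation holds for actual functions of $\hbar$, with a uniform error $O(\hbar^{n-n_1})$ for a fixed $n_1$. Integration over $t$ proves the lemma.
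\end{proof}

The next two lemmas, proved in Appendix \ref{app:flat}, provide the discs and the paths.

\begin{lem}\label{lem:disc}
In a family, let $a_t$ be a smooth path of small critical points that all lie over the same class $[B]$. Let $N_t=(\im X_t(a_t))^\perp$. For all small $r$ and all $t$, every critical point of $f_t|_{\mathbb D_t}$ is critical for $f_t$, and $a_t$ is the only one that lies over $[B]$.
\end{lem}

In this situation, compactness shows that the hypotheses of Lemma \ref{lem:stokes} hold for all observables supported in some neighborhood of $[B]$.

\begin{lem}\label{lem:path}
Let $\mathcal U$ be a $C^\infty$ neighborhood of a flat connection $A$. Every class sufficiently close to $[A]$ has a representative $B$ that is joined to $A$ by a smooth path of flat connections in $\mathcal U$, all fixed by $G_B$.
\end{lem}

\subsection{Changing the flat connection}
\begin{thm}[Change of chart]\label{thm:chart}
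Fix $g$. Every $[A]\in\M$ has an open neighborhood $\M'_A\subset\M_A$ with the following property. Each $[B]\in\M'_A$ has a neighborhood such that $Z_A(O)=Z_B(O)$ for all observables $O$ supported in it.
\end{thm}

\begin{proof}
Choose $\lambda$ below the first positive eigenvalue of $\square$ at $A$. Choose $\mathcal U$ so small that $\lambda$ is not an eigenvalue at any flat connection in $\mathcal U$, and that Lemma \ref{lem:kur} and Proposition \ref{prop:conv} hold there with a common radius. We shrink $\mathcal U$ once more in Step 1. Let $\M'_A$ be given by Lemma \ref{lem:path}. For $[B]\in\M'_A$ we obtain a connection family with $A_0=A$ and $A_1=B$, fixed by $H=G_B$.

\emph{Step 1: the discs.} The operator $K_td_{A_t}$ is the identity on $\ker\Pi_t\cap E^0$. For small $\mathcal U$, the implicit function theorem gives a unique small $\xi_t\in\ker\Pi_t\cap E^0$ such that $B_t=e^{\xi_t}\cdot B$ satisfies $K_t(B_t-A_t)=0$. It is smooth by elliptic regularity. By uniqueness it is $H$-invariant, and $\xi_1=0$.

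Thus $B_t$ has stabilizer $H$. By Lemma \ref{lem:kur}, $a_t=p_t(B_t-A_t)$ is an $H$-fixed critical point of $f_t$ over $[B]$, and $\ker X_t(a_t)=\fh$. It lies in $U$ if $\mathcal U$ is small, and $a_1=0$. We take the discs of Lemma \ref{lem:disc}, oriented so that $X_t(a_t)\colon\fm\to V^1/N_t$ has positive determinant. For $O$ supported close enough to $[B]$, Lemma \ref{lem:stokes} gives $J(0)=J(1)$. Put
\[
\kappa=(2\pi\hbar)^{(\dim V^0-\dim V^1)/2}/\vol H .
\]
We show that $\kappa J(0)=Z_A(O)$ and $\kappa J(1)=Z_B(O)$.

\emph{Step 2: the endpoint $t=0$.} This datum is minimal, so \eqref{eq:ghost} for the constant family applies to all of $V^0$. At $c=0$ the state depends only on $a$, since it has degree zero. Hence on $\cL_0$
\[
\psi^{(0)}=e^{\frac i\hbar(a^+,[a,c])}\,\psi(a).
\]
The Berezin integral gives $\det\big(X_0(a)\colon\fm\to V^1/N_0\big)\,\psi(a)$.

For small $r$, the map $G_A\times_H\mathbb D_0\to V^1$ is a tubular neighborhood of the orbit of $a_0$, and this determinant is its Jacobian. If the support of $O$ is small, the tube contains all critical points over it, by Lemma \ref{lem:kur}(3). We may therefore use a $G_A$-invariant cutoff supported in the tube. As $\psi(a)$ is $G_A$-invariant,
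\[
\int_U\chi\psi\,da=\frac{\vol G_A}{\vol H}\,J(0).
\]
This is the identity $\kappa J(0)=Z_A(O)$.

\emph{Step 3: the endpoint $t=1$.} Let $K_V$ be $d^*\square^{-1}$ on the nonzero modes below $\lambda$, extended by zero. Then $K+K_V$ is the operator of the minimal datum at $B$. The kernel of $K_V$ is smooth, so \eqref{eq:W} gives
\begin{equation}\label{eq:fubini}
\W^{\min}=e^{i\hbar\partial_{K_V}}\W .
\end{equation}
Since $a_1=0$ and $X_1(0)=d_V$, the Lagrangian $\cL_1$ is a neighborhood of zero in $\cH^1_B\oplus\im K_V$. The quadratic form $s$ is nondegenerate on $\im K_V$. For small $r$ we can therefore integrate over $\im K_V$ by ordinary stationary phase, with $a\in\cH^1_B$ as a parameter.

Let $n$ be the dimension of $\im K_V\cap E^1$, and let $Q$ be $*d$ on this space. The Gaussian integral of $e^{is/\hbar}$ over $\im K_V$ is
\[
(2\pi\hbar)^{n/2}\,|\det Q|^{-1/2}\,e^{\frac{\pi i}4\operatorname{sign}Q}\,\det(\square|_\fm)^{1/2}.
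\]
The last three factors turn $\cN$ into $\cN^{\min}$. The first gives the power of $2\pi\hbar$ in \eqref{eq:ZA}, because $\dim V^0=h_B^0+\dim\fm$ and $\dim V^1=h^1_B+\dim\fm+n$.

Let $y(a)$ be the stationary point. The critical value $f_1(a+y(a))$ is the function $f$ of the minimal datum, since both are the critical value of $S_B$ on $a+d^*E^2$. Omit the cutoff for a moment. By Wick's theorem and \eqref{eq:fubini}, the stationary phase expansion has the same Taylor series at $a=0$ as $(2\pi\hbar)^{n/2}\psi^{\min}(a)$. Its coefficients are analytic in $a$ for polynomial $\rho$, and continuous in $\rho$. As in (C1), the two agree on a ball that does not depend on $(L,\rho)$.

The cutoff multiplies the result by $\chi(a+y(a))$, which is a cutoff for $O$ in the chart at $B$. It also adds terms with derivatives of $\chi$, and these vanish near the critical points by (C2). Hence $\kappa J(1)=Z_B(O)$.
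\end{proof}

\subsection{Changing the metric}
\begin{prop}[Change of metric]\label{prop:metric}
Let $g_t$ be a smooth path of metrics. Every $[A]\in\M$ has a neighborhood such that $Z^{g_0}_A(O)=Z^{g_1}_A(O)$ for all observables $O=(L,\rho,C)$ supported in it for which $g_t$ is constant near $L$.
\end{prop}

\begin{proof}
Apply Lemmas \ref{lem:disc} and \ref{lem:stokes} to the metric family at $A$, with $H=G_A$, $\fm=0$, $a_t=0$ and $N_t=V^1$. The factor $\nu(t)$ in the state converts $da/\vol G_A$ for $g_0$ into the same expression for $g_t$. So $J(0)$ and $J(1)$ are the same multiple of $Z_A^{g_0}(O)$ and $Z_A^{g_1}(O)$, respectively.
\end{proof}

\section{Globalization}\label{sec:glob}

\begin{thm}[Gluing]\label{thm:glue}
Fix a metric $g$. There is a unique assignment of a series $Z^g(O)$ to each observable $O=(L,\rho,C)$ with the following properties.
\begin{enumerate}
\item $Z^g(O)=\sum_iZ^g(OO_i)$ for every partition of unity $(O_i)$ on a link disjoint from $L$.
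\item Every $[A]\in\M$ has a neighborhood such that $Z^g(O)=Z_A(O)$ for all $O$ supported in it.
\end{enumerate}
\end{thm}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:pou}.

We first show that $Z_A(O)=Z_{A'}(O)$ whenever $C\subset\M'_A\cap\M'_{A'}$. By Theorem \ref{thm:chart}, each $[B]\in C$ has a neighborhood on which $Z_A=Z_B=Z_{A'}$. These neighborhoods and $\M\setminus C$ cover $\M$. Take a subordinate partition of unity and apply Lemma \ref{lem:sum} in both charts. Observables with empty support contribute zero, so the claim follows.

For general $O$, choose a partition of unity $(O_i)$ on a link disjoint from $L$, with $O_i$ supported in some $\M'_{A_i}$. Define
\begin{equation}\label{eq:global}
Z^g(O)=\sum_iZ_{A_i}(OO_i).
\end{equation}
Let $(O'_j)$, with charts at $A'_j$, be a second choice on a link disjoint from the first. By Lemma \ref{lem:sum} and the claim,
\[
\sum_iZ_{A_i}(OO_i)=\sum_{i,j}Z_{A_i}(OO_iO'_j)=\sum_{i,j}Z_{A'_j}(OO_iO'_j)=\sum_jZ_{A'_j}(OO'_j).
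\]
If the two links meet, we compare both with a third. So \eqref{eq:global} is well defined. Property (1) follows by applying Lemma \ref{lem:sum} to each term of \eqref{eq:global}, computed on a link disjoint from the given partition. Property (2) holds on $\M'_A$, by the claim and Lemma \ref{lem:sum}.
\end{proof}

Let $L$ be framed. A metric is \textsf{adapted} to $L$ if each component has a tubular neighborhood, compatible with its orientation and framing, that is isometric to the product of $\R/\mathbb Z$ and a flat disc. For a component $\cC$ of $\M$ and an adapted metric $g$, we put
\[
Z(M,L,\rho;\cC)=Z^g\big(L,\rho,\cC\cap\Sigma(L,\rho)\big).
\]

\begin{thm}[Topological invariance]\label{thm:main}
The series $Z(M,L,\rho;\cC)$ does not depend on the adapted metric. It is invariant under isotopies of the framed link and under isomorphisms of $(M,P,L,\cC)$ that preserve orientations and the framing of $L$. It has the form $\sum z_{\alpha,j}\hbar^\alpha(\log\hbar)^j$, where the $\alpha$ are rational with bounded denominator, $\alpha\ge\frac12\min_\cC(h^0_A-h^1_A)$ and $0\le j\le\max_\cC h^1_A$.
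\end{thm}

\begin{proof}
The form of the series follows from \eqref{eq:ZA} and \eqref{eq:global}, where we may use charts centered in $\cC$. The construction is natural under isomorphisms that also carry the metric along. A diffeomorphism isotopic to the identity lifts to $P$ and acts trivially on $\M$. So it suffices to prove independence of the metric.

Let $g$ and $g'$ be adapted. By the uniqueness of tubular neighborhoods, we can apply a diffeomorphism isotopic to the identity and assume that they agree near $L$. Write $g'-g=\sum_i\theta_i\,(g'-g)$, where $\theta_i\ge0$, $\sum_i\theta_i\le1$, and each $\theta_i$ is supported in a ball disjoint from $L$. Adding the terms one at a time, we reduce to the case where $g$ and $g'$ differ only in one such ball.

Let $g_t$ be the linear path from $g$ to $g'$. Cover $\M$ by neighborhoods on which Proposition \ref{prop:metric} holds and on which Theorem \ref{thm:glue}(2) holds for both metrics. By Lemma \ref{lem:pou}, there is a subordinate partition of unity $(O_i)$ on a link $L'$ that avoids $L$ and the ball. Then $g_t$ is constant near $L\sqcup L'$, and
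\[
Z^g(O)=\sum_iZ^g_{A_i}(OO_i)=\sum_iZ^{g'}_{A_i}(OO_i)=Z^{g'}(O).\qedhere
\]
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Isolated flat connections}
If $[A]$ is isolated, then $Z(M;[A])$ is the single integral \eqref{eq:ZA}, and no auxiliary link is needed. If $A$ is acyclic, this is $\cN/|G_A|$ times the sum over trivalent graphs. It is the series of \cite{Wi,AS1,AS2}, up to the normalization of the counterterm. If $h^0_A=0$, $h^1_A=1$ and $f$ vanishes to order $m\ge3$, the series starts with a nonzero multiple of $\hbar^{1/m-1/2}$.

\subsection{Unobstructed flat connections}
Call $A$ \textsf{unobstructed} if $f\equiv0$ for its minimal datum. Near such a point $\operatorname{Hom}(\pi_1M,G)$ is a manifold of dimension $\dim G-h^0_A+h^1_A$. So $h^0_A-h^1_A$ is locally constant there, although the stabilizer may jump. On the principal stratum, $G_A$ acts trivially on $\cH^1_A$, and $\cH^1_A=T_{[A]}\M$.

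\begin{prop}\label{prop:smooth}
Let $O=(L,\rho,C)$ be supported in a connected open set of unobstructed points. Then $Z^g(O)$ is $(2\pi\hbar)^{(h^0-h^1)/2}$ times a power series in $\hbar$. The constant term of this series is
\[
\int W_\rho(A)\,e^{\frac{\pi i}4(\eta_A-\eta_0\dim G)}\,\frac{\cT\,da}{\vol G_A},
\]
where the integral is over the part of $C$ in the principal stratum, with minimal data.
\end{prop}

\begin{proof}
The first assertion follows from \eqref{eq:amp}. In the chart at $A$, the constant term is $\int_CW_\rho\,d\mu_A$, where $\mu_A$ is the image in $\M_A$ of the measure $\cN|_{\hbar=0}\,w\,da/\vol G_A$. By Lemma \ref{lem:pou}, the functions $1_CW_\rho$ include continuous partitions of unity of arbitrarily small mesh, so they determine a measure. By Theorem \ref{thm:glue}, the $\mu_A$ are therefore locally the restrictions of one measure. The complement of the principal stratum is a null set. At a principal point $[A]$, the density can be read off in the chart centered at $A$, where $w(0)=1$.
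\end{proof}

\subsection{The 3-torus}
We need the following expansion. Write $a=(a_1,a_2,a_3)\in(\R^3)^3$.

\begin{lem}\label{lem:det}
There is a locally finite measure $\mu$ without atoms on the matrices of rank at most one such that, for every Schwartz function $u$ and $h\to0^+$,
\[
\int u\cos\frac{\det a}h\,da=h^2\mu(u)-\frac{(2\pi)^5}2h^3u(0)+o(h^3),\qquad\int u\sin\frac{\det a}h\,da=o(h^2).
\]
\end{lem}

\begin{proof}
Let $\hat u(\xi,a_2,a_3)=\int e^{i\xi\cdot a_1}u\,da_1$. Substitute $a_2=r\theta$ and $a_3=x\theta+hz/r$, with $\theta\in S^2$, $x\in\R$ and $z\perp\theta$. This gives
\[
\int ue^{i\det a/h}da=h^2\int_0^\infty\Phi(r,h/r)\,dr,\qquad \Phi(r,y)=\int\hat u(\theta\times z,r\theta,x\theta+yz)\,dz\,dx\,d\theta .
\]
The function $\Phi$ and its $y$-derivatives decrease rapidly in $r$, uniformly in $y$. The cosine and the sine correspond to the even and odd parts of $\Phi$ in $y$. Dominated convergence gives the estimate for the sine. It also gives the leading term for the cosine, with
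\[
\mu(u)=\int_0^\infty\Phi(r,0)\,dr=(2\pi)^2\int u(x'\theta,r\theta,x\theta)\,dx'\,dr\,dx\,d\theta .
\]
The even part satisfies $|\Phi^{\rm ev}(r,y)-\Phi(r,0)|\le C\min(y^2,1)$. Substituting $r=h/y$, we get
\[
\frac1h\int_0^\infty\big(\Phi^{\rm ev}(r,h/r)-\Phi(r,0)\big)dr\longrightarrow\ell(u)=\int_0^\infty\big(\Phi^{\rm ev}(0,y)-\Phi(0,0)\big)\frac{dy}{y^2}.
\]
So $\ell(u)=0$ if $u$ vanishes on $\{a_2=0\}$. The cosine integral is symmetric in $a_1,a_2,a_3$, so the same holds for $\{a_1=0\}$ and $\{a_3=0\}$. A Schwartz function vanishing at the origin is a sum of three such functions. Hence $\ell(u)$ is a multiple of $u(0)$.

To find the multiple, take $u=e^{-|a|^2/2}$. For standard Gaussian vectors, $|a_2\times a_3|$ has density $xe^{-x}$ on $x>0$. So the integral equals
\[
(2\pi)^{9/2}\int_0^\infty xe^{-x}e^{-x^2/2h^2}dx=(2\pi)^{9/2}\big(h^2-\sqrt{\pi/2}\,h^3+O(h^4)\big).\qedhere
\]
\end{proof}

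\begin{thm}\label{thm:torus}
For $G=SU(2)$ and $\langle X,Y\rangle=-\operatorname{tr}XY$,
\[
Z(T^3;\M)=\frac{2\pi}\hbar-1+o(1).
\]
\end{thm}

\begin{proof}
We use the flat metric on $\R^3/\mathbb Z^3$. At every flat connection, $\square|_{E^1}$ consists of three copies of $\square|_{E^0}$, and the spectrum of $*d$ is symmetric. So $\cN=1$. Reversing the orientation conjugates each term of \eqref{eq:global}. Since $T^3$ has an orientation-reversing isometry, $Z$ is real, and we may take real parts term by term.

The group $SU(2)$ is a sphere of radius $\sqrt2$. Its volume is $4\sqrt2\,\pi^2$, and a maximal torus $T$ has length $2\sqrt2\,\pi$. The space $\M$ is the quotient of $T\times T\times T$ by inversion. It is connected and has eight singular points, at which all holonomies are central.

At the other points, $G_A=T$, $h^1_A=3$ and $f\equiv0$. By \eqref{eq:amp}, the real part of a local integral there is $\mathrm{const}/\hbar+O(\hbar)$.

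At a singular point, $h^0_A=3$ and $h^1_A=9$. The harmonic forms are constant, so they are closed under the bracket. Hence $b(a)=a$ and $f(a)=\langle a_1,[a_2,a_3]\rangle=\sqrt2\det a$. Apply Lemma \ref{lem:det} with $h=\hbar/\sqrt2$. By \eqref{eq:amp}, the real part of a local integral is
\[
\frac{(2\pi\hbar)^{-3}}{4\sqrt2\,\pi^2}\Big(\frac{\hbar^2}2\mu(\chi u_0)-\frac{(2\pi)^5\hbar^3}{4\sqrt2}(\chi u_0)(0)+o(\hbar^3)\Big).
\]
Its constant term is $-\frac18(\chi u_0)(0)$. The numbers $(\chi u_0)(0)$ sum to $1$ over a partition of unity. So each singular point contributes $-\frac18$.

In every chart, the coefficient of $\hbar^{-1}$ is given by a measure without atoms. As in Proposition \ref{prop:smooth}, these measures agree, so their total mass can be computed on the smooth stratum. The leading term is therefore
\[
\frac1{2\pi\hbar}\cdot\frac{(\vol T)^3}{2\vol T}=\frac{2\pi}\hbar.\qedhere
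\]
\end{proof}

\appendix

\section{The propagator}\label{app:prop}

We prove Proposition \ref{prop:prop}. A form on $SM\times I$ is \textsf{horizontal} if it vanishes on vectors tangent to the spheres, and \textsf{basic} if it is pulled back from $M\times I$. It is \textsf{odd} if it changes sign under the antipodal map. A closed horizontal form is basic, so a closed, horizontal, odd form is zero.

In a local flat trivialization, $K$ equals the untwisted operator $K^0$ tensored with $1_\g$, modulo a smoothing operator. This holds smoothly in $t$, because parametrices are unique modulo smoothing operators. Smooth kernels have basic boundary values. So Sections \ref{ss:A1} and \ref{ss:A2} only need to treat $K^0$.

\subsection{A fixed metric}\label{ss:A1}
Let $r$ be the distance from $x$ to $y$. By Hadamard's construction, the Green kernel of $\square$ is $\gamma/r$ plus a smooth kernel, where $\gamma=j\gamma_0+r^2\gamma_1$. Here $\gamma_1$ is smooth, and $j=1+O(r^2)$ is a smooth function. The form $\gamma_0=\pm\frac1{4\pi}\varpi^1\varpi^2\varpi^3$ represents parallel transport. In it $\varpi^i=e^i(x)-e^i(y)$, for an orthonormal coframe at $y$ that is transported to $x$ along the geodesic.

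Let $\mathcal E$ be the gradient of $r^2/2$ in $x$. Modulo smooth kernels, the kernel of $K^0$ is
\[
\pm\big(r^{-3}j\,\iota_{\mathcal E}\gamma_0+r^{-1}(\iota_{\mathcal E}\gamma_1+d_x^*\gamma)\big).
\]
The coefficients of $\iota_{\mathcal E}\gamma_1+d^*_x\gamma$ vanish on the diagonal, since $\mathcal E$ and $\nabla_x\gamma$ do. So the second term is smooth on $C_2(M)$, and its boundary value is odd and horizontal.

Write $x=\exp_y(r\theta)$. The Jacobi equation gives $\varpi=\theta\,dr+r\nabla\theta+r^2\varpi_2$, where $\varpi_2$ is smooth and has no $dr$ component. Hence
\[
r^{-3}\iota_{\mathcal E}(\varpi^1\varpi^2\varpi^3)=\tfrac12\det(\theta,\nabla\theta+r\varpi_2,\nabla\theta+r\varpi_2).
\]
So the first term is smooth too, and its boundary value is the normalized vertical volume form.

The boundary value of the kernel is thus the sum of a basic form and an odd form. Its differential is basic by \eqref{eq:hodge}, so the odd part is closed. The odd part differs from $\omega$ by a closed, horizontal, odd form. Hence it equals $\omega$.

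\subsection{Metric families}\label{ss:A2}
The $dt$ component of $\tK$ is $\pm K\dot K$. Differential operators, parametrices of elliptic differential operators, and their products and $t$-derivatives have symbols whose homogeneous terms satisfy $\sigma_n(x,-\xi)=(-1)^n\sigma_n(x,\xi)$. In dimension three their kernels contain no logarithms, because the coefficients of the logarithms are integrals of odd functions over $S^2$. Modulo a smooth kernel, such an operator of order $-m<0$ therefore has a kernel with an expansion $\sum_{n\ge m-3}k_n(x,z)$, where $z=x-y$. The coefficients of $k_n$ are homogeneous of degree $n$ in $z$ and have parity $(-1)^{n+1}$. The part with $n\ge0$ is smooth on $C_2(M)$, and its boundary value is odd and horizontal.

The operator $K^0\dot K^0$ has order $-2$. Its principal symbol is a combination of double contractions $\iota_i\iota_j$, so its leading kernel has the form $k_{-1}=\sum_i\kappa_i(x,z)\,dz^i$. The function $\sum_i\kappa_iz^i$ on the sphere is odd. It depends linearly and $SO(3)$-equivariantly on the symmetric tensor $\dot g_x$. Symmetric tensors have spins $0$ and $2$, while odd functions on $S^2$ have only odd spins. So this function is zero. Thus $k_{-1}$ has no $dr/r$ term, and $\zeta$ is smooth on $C_2(M)\times I$.

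The boundary value is again the sum of a basic form and an odd form. The odd part is closed by \eqref{eq:DK}, since $F=0$. By Section \ref{ss:A1} it equals $\omega+dt\wedge\alpha$, where $\alpha$ is a closed odd 1-form on $SM$ for each $t$. On each sphere, $\alpha$ is the differential of an odd function that depends linearly and equivariantly on $\dot g_x$. This function vanishes by the same argument. So $\alpha$ is horizontal, and hence zero.

\subsection{Connection families}
Locally $K_t$ is conjugate to $K^0\otimes1_\g$ by a $t$-dependent gauge transformation, modulo smoothing operators. So the part of $\zeta$ without $dt$ is covered by Section \ref{ss:A1}. Moreover $\dot K=[K,u]$ modulo smoothing operators, for a function $u$ with values in $\operatorname{End}\g$. Hence $K\dot K$ has order $-3$, and its principal symbol is again a combination of the $\iota_i\iota_j$. Its kernel is therefore smooth on $C_2(M)$. The leading term $k_0=\sum_i\kappa_i\,dz^i$ restricts to zero on the boundary, because each $dz^i$ does. So the boundary value of the $dt$ component is basic. This proves part (1).

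\subsection{Coincident points}
We prove part (2) at a point $x_0$. Use normal coordinates at $x_0$ for $g_t$, with respect to a frame that is $\nabla$-parallel along $\{x_0\}\times I$. In the variables $(x,z,t)$, with $y=x+z$, write $\zeta=\zeta_0+\zeta_1+\zeta_2$ according to the degree in $dz$. Part (1) gives $|\zeta_j|\le C|z|^{-j}$. The connection form vanishes at $x_0$, so there $\omega$ has no term of vertical degree one. This improves the middle bound to
\[
|\zeta_1|\le C\big(1+|x-x_0|/|z|\big).
\]

Fix a unit vector $e$. Pull back $\int_y\zeta(x,y)\ad_{u(y)}\zeta(y,x')$ by $x'=x+he$, and evaluate at $x=x_0$. As $h\to0^+$, this tends to the boundary value. Put $z'=z-he$. The component of the integrand of degree three in $dz$ is bounded by
\[
C\big(|z|^{-2}+|z'|^{-2}+h|z|^{-2}|z'|^{-1}\big)\le C'\big(|z|^{-2}+|z'|^{-2}\big),
\]
since $h\le|z|+|z'|$. These bounds are uniformly integrable, so we may pass to the limit under the integral. \qed

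\section{Flat connections}\label{app:flat}

We use Sobolev completions of high order and the slice theorem for the gauge group \cite[Section 4.2]{DK}. We also use that a real analytic or semialgebraic set is locally connected by piecewise analytic arcs \cite{BM}. Such arcs can be parametrized smoothly.

\subsection{Proof of Lemma \ref{lem:kur}}
The analytic implicit function theorem gives $b(a)$, and it is smooth by elliptic regularity. Let $\Omega$ be the curvature of $A+b$. By \eqref{eq:hodge}, the equation for $b$ is equivalent to
\[
\Pi b=a,\qquad Kb=0,\qquad K\Omega=0 .
\]
This gives the second assertion of (1). It also gives $df_a(\dot a)=(\Omega,\dot b)=(\Omega,\dot a)$. At a critical point we therefore have $\Pi\Omega=0$. The Bianchi identity then gives $\Omega=Kd\Omega=-K[b,\Omega]$. As $b$ is small, $\Omega=0$.

For $c\in V^0$, put
\[
\xi=(1+K\ad_b)^{-1}c,\qquad y=d_{A+b}\xi,\qquad X(a)c=py .
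\]
These $\xi$ are exactly the sections with $Kd_{A+b}\xi=0$, and $c=p\xi$. We have $y=\Pi y+Kdy$. So $df_a(py)=(\Omega,y)=0$ by the Bianchi identity. If $A+b$ is flat and $py=0$, then $y=-K[b,y]$, so $y=0$. This proves (2).

For a minimal datum, $\ad_c$ commutes with $K$. Hence $\xi=c$ and $X(a)c=[a,c]$. The condition $Kb=0$ is now the Coulomb gauge, so the rest of (3) is the slice theorem. \qed

\subsection{Proof of Lemma \ref{lem:disc}}
The rank of $X_t(a_t)$ is $\dim V^0-\dim G_B$, so $N_t$ is smooth in $t$. For $a$ near $a_t$, the spaces $N_t$ and $\im X_t(a)$ span $V^1$, and $df_t$ vanishes on the second. This gives the first assertion.

The gauge orbit of $B$ is a closed embedded submanifold. Near $A_t+b_t(a_t)$ it is transverse to $A_t+\ker K_t$, because $K_td_{A_t+b}$ is invertible on $\ker\Pi_t\cap E^0$ for small $b$. The intersections form a smooth family of manifolds of flat connections. By Lemma \ref{lem:kur}, $p_t$ identifies them with the sets of critical points over $[B]$ near $a_t$, and their tangent spaces at $a_t$ with $\im X_t(a_t)$. This space is complementary to $N_t$. The inverse function theorem and the compactness of $I$ give the second assertion. \qed

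\subsection{Proof of Lemma \ref{lem:path}}
Take the minimal datum at $A$. The action of $G_A$ on $\cH^1_A$ has finitely many conjugacy classes of stabilizers $H$. For each of them, $(\Crit f)^H$ is a real analytic set containing $0$. So, given a ball around $0$, every sufficiently small critical point $a$ is joined to $0$ inside this ball by a smooth path of critical points fixed by the stabilizer of $a$. Apply the equivariant map $a\mapsto A+b(a)$. It is continuous for the $C^\infty$ topology and preserves stabilizers. \qed

\subsection{Proof of Lemma \ref{lem:pou}}
We first find a link for which the map $\hol_{L'}\colon\M\to(G/\mathrm{Ad})^m$ has finite fibers. This is a form of a theorem of Vinberg \cite{Vi}, and we use Richardson's tangent space argument \cite{Ri}.

Embed $G$ in $U(n)$. On pairs of homomorphisms $\varphi,\varphi'\colon\pi_1M\to G$, consider the polynomial functions $\operatorname{tr}\varphi(\gamma)-\operatorname{tr}\varphi'(\gamma)$, for $\gamma\in\pi_1M$. The ideal they generate is generated by finitely many of them, say for $\gamma_1,\dots,\gamma_m$. Let $L'$ represent these classes. Characters determine unitary representations, so each fiber of $\hol_{L'}$ lies in one $U(n)$-conjugacy class.

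The homomorphisms into $G$ in such a class form a semialgebraic set, which has finitely many components. Along a smooth path $\varphi_t$ in this set we have $\dot\varphi\varphi^{-1}=\xi-\mathrm{Ad}_\varphi\xi$ for a smooth path $\xi_t\in\mathfrak u(n)$. The orthogonal projection onto $\g$ commutes with $\mathrm{Ad}\,G$, so we may take $\xi_t\in\g$. Integrating, we see that the path stays in one $G$-orbit. Hence the fibers are finite.

Now fix an open cover of $\M$ and a point $y\in(G/\mathrm{Ad})^m$. Choose disjoint open neighborhoods of the points of the fiber over $y$, each contained in a member of the cover. By compactness, their union contains the preimage of a neighborhood of $y$. Let $(\sigma_\alpha)$ be a finite, smooth, conjugation invariant partition of unity on $G^m$, subordinate to these neighborhoods of the points $y$. Let $C_{\alpha j}$ be the intersections of $\Sigma(L',\sigma_\alpha)$ with the corresponding disjoint open sets. This is the required partition of unity. The map $\hol_{L'}$ on $\M$ depends only on the free homotopy classes of the components, which gives the remaining assertions. \qed

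\end{document}
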